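\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rr}{\varrho}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dy}{\,{\rm d}y}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\data}{\texttt{data}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}

\title[Schauder theory for nonuniformly parabolic systems]{Sharp Schauder theory for nonuniformly parabolic systems with $(p,q)$-growth}
\author{Claude}
\date{Autonomous unpublished manuscript}
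\subjclass[2020]{35K40, 35K92, 35B65, 49N60}
\keywords{Schauder estimates, parabolic systems, nonuniform ellipticity, $(p,q)$-growth}

\begin{document}

\begin{abstract}
Bounded solutions to parabolic systems with radial structure, $(p,q)$-growth and coefficients that are $\alpha$-H\"older continuous in space and measurable in time are shown to have H\"older continuous gradient whenever $1<p\le q<p+\alpha$. The ellipticity ratio may be unbounded. The threshold is optimal, and so is its variant for H\"older constants that are only integrable in time.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}
This paper deals with vector-valued solutions $u\colon\Omega_T\to\R^N$ of the system
\begin{equation}\label{sys}
\partial_tu-\diver a(x,t,Du)=0\quad\mbox{in }\Omega_T,\qquad a(x,t,z)=g(x,t,|z|)\frac{z}{|z|}.
\end{equation}
For large $|z|$, the eigenvalues of $\partial_za$ are only known to lie between multiples of $|z|^{p-2}$ and $|z|^{q-2}$, so their ratio may be unbounded. The coefficients cannot be differentiated: we merely ask that
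\[
|a(x_1,t,z)-a(x_2,t,z)|\le\gamma(t)|x_1-x_2|^\alpha(1+|z|)^{q-1},\qquad\gamma\in L^d(0,T).
\]
We determine how large $q-p$ can be before Schauder theory breaks down. The answer does not depend on the dimensions $n$ and $N$, and it covers all $p>1$, degenerate and singular systems included.

\begin{theorem}\label{t1}
Assume \eqref{ref}--\eqref{gamma} and
\begin{equation}\label{pq}
q<p+\alpha-\frac pd.
\end{equation}
Then every locally bounded weak solution $u$ of \eqref{sys} has locally H\"older continuous gradient. More precisely, if $Q_{2\rr}\subseteq\Omega_T$, $\rr\le1$ and $\osc_{Q_{2\rr}}u\le\omega$, then
\begin{equation}\label{est}
\|Du\|_{L^\infty(Q_{\rr/4})}\le c\left(\frac{1+\omega}{\rr}\right)^{\beta_1},\qquad[Du]_{C^{\beta_2,\beta_2/2}(Q_{\rr/8})}\le C,
\end{equation}
with $c\equiv c(\data)$, $\beta_1\equiv\beta_1(n,p,q,\alpha,d)$, and with $C$ and $\beta_2\in(0,1)$ depending on $(\data,\omega,\rr)$.
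\end{theorem}

On the borderline $q=p+\alpha$, the gradient can be singular only where the solution is discontinuous.

\begin{theorem}\label{t2}
Assume \eqref{ref}--\eqref{gamma} and
\begin{equation}\label{pqe}
d=\infty,\qquad q=p+\alpha.
\end{equation}
There is $\omega_0\equiv\omega_0(\data)>0$ such that \eqref{est} holds whenever $\omega\le\omega_0$. In particular, continuous weak solutions have locally H\"older continuous gradient.
\end{theorem}

Beyond the threshold, regularity fails for every $p$, already for the double phase system
\begin{equation}\label{dp}
\partial_tu-\diver\left(|Du|^{p-2}Du+b(x,t)|Du|^{q-2}Du\right)=0 .
\end{equation}

\begin{theorem}\label{t3}
Let $1<p\le q$, $\alpha\in(0,1]$ and $d\in(2/\alpha,\infty]$ satisfy $q>p+\alpha-p/d$. For all $n,N$ there are a cylinder $\Omega_T$, a bounded coefficient $0\le b\in L^d(0,T;C^{0,\alpha}(\Omega))$ and a bounded weak solution of \eqref{dp} whose gradient is not locally bounded in $\Omega_T$.
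\end{theorem}

Notation and assumptions are collected in Sections \ref{not}--\ref{ma}. Besides \eqref{dp}, the theorems apply to profiles such as
\[
g(x,t,s)=s^{p-1}+b(x,t)\int_0^s\tau^{q-2}\sin^2\tau\dd\tau,
\]
whose ellipticity ratio reaches the order $|z|^{q-p}$ at every point where $b>0$. We record three consequences.

\begin{corollary}\label{c1}
If $\max\{q,2\}\le p(n+2)/n$, then local boundedness need not be assumed in Theorem \ref{t1}.
\end{corollary}

\begin{corollary}\label{c2}
Replace $\eqref{ref}_2$ and \eqref{gamma} by the Sobolev condition $|\partial_xg(x,t,s)|\le\tilde\gamma(x,t)(1+s)^{q-1}$, where $\tilde\gamma\in L^d(\Omega_T)$ and $d>n+2$. Then Theorem \ref{t1} and Corollary \ref{c1} hold in the range
\begin{equation}\label{pqs}
q<p+1-\frac{n+p}{d}.
\end{equation}
\end{corollary}

\begin{corollary}\label{c3}
Let $g$ and $\gamma$ in \eqref{ref} be independent of $t$, let $G(x,s):=\int_0^sg(x,\tau)\dd\tau$ and $q<p+\alpha$. Then bounded local minimizers $u\colon\Omega\to\R^N$ of $\int G(x,|Du|)\dx$ have locally H\"older continuous gradient.
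\end{corollary}

Two borderline questions are not settled here: equality in \eqref{pq} when $d<\infty$, and the continuity of bounded vector-valued solutions under \eqref{pqe}.

\smallskip
We now compare these statements with earlier work. Everywhere regularity is false for general systems, and the radial structure in \eqref{sys} is the classical condition that restores it, after Uhlenbeck \cite{uh} and DiBenedetto and Friedman \cite{df}. Recent results for bounded ellipticity ratio include \cite{bdgls} on $p$-Laplace systems with H\"older coefficients, \cite{oss} on autonomous systems with Orlicz growth, and \cite{an} on Orlicz equations.

For $(p,q)$-growth in the sense of Marcellini \cite{ma}, parabolic gradient bounds were obtained in \cite{bdm,si} by differentiating the equation. Our starting point is the paper of De Filippis \cite{de}, who constructed a solution with bounded gradient for coefficients with $\partial_xa$ controlled by an $L^d$ function, provided that
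\[
q<p+\frac2{n+2}-\frac pd,\qquad p>\frac{2nd}{(n+2)(d-2)},\qquad d>\max\Big\{\frac p2,1\Big\}(n+2).
\]
Her result concerns general scalar equations, and she notes that it extends to radial systems. This range is strictly contained in that of Corollaries \ref{c1}--\ref{c2}, which moreover apply to every finite energy solution.

With H\"older coefficients and unbounded ellipticity ratio, even the elliptic problem was solved only recently, by De Filippis and Mingione \cite{dm1,dm2}, who reached the bound $q/p<1+\alpha/n$ for scalar minimizers. For bounded minimizers, the condition $q\le p+\alpha$ goes back to the theory of double phase integrals \cite{cm,bcm}, which are uniformly elliptic at each point; see \cite{elm,bds} for stationary counterexamples. For the parabolic system \eqref{dp}, higher integrability of the gradient is known under $q\le p+2\alpha/(n+2)$ \cite{kkm} and, for bounded solutions, under $q\le p+\alpha$ \cite{ko1,cgk}. For $N=1$, H\"older continuity of $u$ is proved in \cite{kms}, and Lipschitz continuity in \cite{ss} by viscosity methods, when $b$ is Lipschitz in space and almost monotone in time. Gradient regularity for systems with $b=b(t)$ is in \cite{oh}. We are not aware of previous Schauder estimates for parabolic systems with unbounded ellipticity ratio, and Corollary \ref{c3} appears to be new as well.

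\smallskip
The difficulty is the following. For systems one cannot compare solutions pointwise, double the variables, or truncate finite differences. One can freeze the coefficients, but each use of the frozen system costs a power of the ellipticity ratio, and the sharp threshold is lost. We instead modify the system \emph{only where the gradient is large}. Given a level $k$, we leave $g(x,t,s)$ unchanged for $s\le k$, and for $s\ge2k$ we mollify it in $x$ at a scale that depends on $s$. The new system is still radial and monotone. It can be differentiated on the set where the gradient exceeds $2k$, which is the only set involved in the energy estimates above that level. It also differs from \eqref{sys} only on $\{|Du|>k\}$, and by a small relative error. Comparing the two systems therefore gives a closed inequality for the tails of $|Du|$, free of the ellipticity ratio, and the tails decay faster than any power. After this, polynomial losses are harmless and freezing can be used.

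Several ingredients have precedents. Mollification at a variable scale is modelled on symbol smoothing \cite{ta}, with $|z|$ in the role of the frequency. The tail iteration is in the spirit of \cite{cp}, and the interpolation that exploits boundedness is of the type used in \cite{ckp}. Proving arbitrarily high integrability before the Lipschitz bound is the order followed in \cite{dm2}. The iteration of levels in Section \ref{inf} is inspired by \cite{km}. Section \ref{hol} combines the alternative of \cite{df} with a nonlinear comparison system, a device used by Ok \cite{ok} for autonomous elliptic systems; as there, no continuity of $\partial_sg$ is needed.

\subsubsection*{Organization of the paper}
Section \ref{pre} fixes the setting and the tools. Section \ref{high} contains the decay of the tails, which is the core of the paper. Theorems \ref{t1}--\ref{t2} and the corollaries are proved in Section \ref{grad}, and Theorem \ref{t3} in Section \ref{sharp}.

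\section{Preliminaries}\label{pre}
\subsection{Notation}\label{not}
Throughout, $\Omega\subset\R^n$ is open and bounded, $n\ge2$, $N\ge1$, $\Omega_T:=\Omega\times(0,T)$ and $y=(x,t)$. We use backward cylinders $Q_\rr(y_0):=B_\rr(x_0)\times(t_0-\rr^2,t_0)$ and omit the center when it is fixed. A \emph{cut-off function} in a cylinder is a Lipschitz function with values in $[0,1]$ that vanishes near the parabolic boundary. Suprema and oscillations are essential ones, $(w)_Q$ is the mean of $w$ on $Q$, and
\[
E(w;Q):=\fint_Q|Dw-(Dw)_Q|^2\dy .
\]
We fix an even mollifier $0\le\phi\in C_c^\infty(B_1)$, set $\phi_\eps:=\eps^{-n}\phi(\cdot/\eps)$, and write $[w]_\eps:=w*\phi_\eps$ for mollification in space only. The exponent conjugate to $d$ is $d'$. Unless otherwise stated, the constants $c$ and those implicit in $\lesssim$ and $\approx$ depend at most on
\[
\data:=\big(n,N,\nu,L,p,q,\alpha,d,\|\gamma\|_{L^d(0,T)}\big).
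\]

\subsection{Main assumptions}\label{ma}
The profile $g\colon\Omega_T\times[0,\infty)\to[0,\infty)$ is measurable in $t$ and locally absolutely continuous in $s\in[0,\infty)$, with $g(x,t,0)=0$. For some $1<p\le q$, $0<\nu\le L$, $\mu\in[0,1]$ and $\alpha\in(0,1]$,
\begin{equation}\label{ref}
\begin{cases}
\ \nu(\mu+s)^{p-2}\le\partial_sg(x,t,s)\le L\left[(\mu+s)^{p-2}+(\mu+s)^{q-2}\right]\\
\ |g(x_1,t,s)-g(x_2,t,s)|\le\gamma(t)|x_1-x_2|^\alpha(1+s)^{q-1}
\end{cases}
\end{equation}
for all $x,x_1,x_2\in\Omega$, $t\in(0,T)$ and a.e. $s>0$, where
\begin{equation}\label{gamma}
\gamma\in L^d(0,T),\qquad 2/\alpha<d\le\infty .
\end{equation}
We set $G(x,t,s):=\int_0^sg(x,t,\tau)\dd\tau$ and often omit $(x,t)$ from $a,g,G$. All estimates take place on time intervals of length at most one. We may therefore assume that $\gamma\ge1$ and, \emph{under \eqref{pq}, that $d<\infty$}.

\begin{definition}\label{d1}
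A weak solution of \eqref{sys} is a map $u\in L^\infty(0,T;L^2(\Omega,\R^N))\cap L^p(0,T;W^{1,p}(\Omega,\R^N))$ with finite energy, that is $a(x,t,Du)\cdot Du\in L^1(\Omega_T)$, such that
\[
\int_{\Omega_T}\left[u\cdot\partial_t\varphi-a(x,t,Du)\cdot D\varphi\right]\dy=0\quad\mbox{for all }\varphi\in C_c^\infty(\Omega_T,\R^N).
\]
\end{definition}
We stress that $Du\in L^q$ is not required.

\subsection{Auxiliary results}
\subsubsection*{On linear parabolic problems}
We use the following classical facts about weak (sub-, super-) solutions in the local energy class.

\begin{lemma}\label{lin}
Let $\A(x,t)$ be measurable and symmetric with eigenvalues in $[1/\Lambda,\Lambda]$, and let $\mathcal L:=\partial_t-\diver(\A D\,\cdot\,)$. In {\rm(i)--(iii)}, $Y$ is scalar.
\begin{itemize}
\item[(i)] If $Y\ge0$ and $\mathcal LY\le0$ in $Q_r$, then $\sup_{Q_{r/2}}Y\le c\Lambda^c\fint_{Q_r}Y\dy$ with $c\equiv c(n)$.
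\item[(ii)] If $Y\ge0$ and $\mathcal LY\ge0$ in $Q_1$ and $\sigma\in(0,1/4)$, then $\int_{B_{1-\sigma}\times(\sigma-1,-\sigma)}Y\dy\le c(n,\Lambda,\sigma)\inf_{Q_\sigma}Y$.
\item[(iii)] If $\mathcal LY=0$ in $Q_1$, then $[Y]_{C^{\beta_0,\beta_0/2}(Q_{1/2})}\le c\|Y\|_{L^2(Q_1)}$, with $c$ and $\beta_0\in(0,1)$ depending on $n,\Lambda$.
\item[(iv)] If $\A$ acts on $\R^{N\times n}$ and $\mathcal Lw=0$ in $Q_1$, then $\int_{Q_{1/2}}|Dw|^{2+2\kappa}\dy\le c(\int_{Q_1}|Dw|^2\dy)^{1+\kappa}$, with $c$ and $\kappa\in(0,1)$ depending on $n,N,\Lambda$.
\item[(v)] If $\partial_tw-h_0(t)\Delta w=\diver F$ in $Q_1$ with $1/\Lambda\le h_0\le\Lambda$, then for $\beta,\sigma\in(0,1)$
\[
E(w;Q_\sigma)\le c(n,N,\Lambda,\beta)\,\sigma^{2\beta}\Big(E(w;Q_1)+\sup_t[F(\cdot,t)]_{C^{0,\beta}(B_1)}^2\Big).
\]
\end{itemize}
\end{lemma}
For (i)--(iii) see \cite{mo} and \cite[Chapter VI]{li}. The dependence on $\Lambda$ in (i) is polynomial because $\Lambda$ enters Moser's iteration only through a fixed power in the Caccioppoli inequality. Item (iv) is in \cite{gs}. Item (v) is Campanato's comparison argument \cite{ca}; it needs no regularity in time, since $F(x_0,t)$ is divergence free and $h_0$ is removed by a change of time.

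We also need the standard iteration lemma \cite[Lemma 6.1]{gi}.
\begin{lemma}\label{iter}
Let $\mathcal Z\ge0$ be bounded on $[r_1,r_2]$ and let $\mathcal Z(\tau_1)\le\frac12\mathcal Z(\tau_2)+B(\tau_2-\tau_1)^{-\beta}$ for all $r_1\le\tau_1<\tau_2\le r_2$. Then $\mathcal Z(r_1)\le c(\beta)B(r_2-r_1)^{-\beta}$.
\end{lemma}

\subsubsection*{Tools for radial systems}
Given $\tilde\mu\in(0,2]$ and $K\ge1$, we set
\[
\ell(s):=\tilde\mu+\min\{s,K\},\quad\lambda(s):=\ell(s)^{p-2},\quad\Phi(s):=\lambda(s)s^2,\quad W(z_1,z_2):=\lambda(|z_1|+|z_2|)|z_1-z_2|^2 .
\]
\begin{definition}\label{d2}
A profile $g$, defined for all $x\in\R^n$, is \emph{regular} if it is measurable in $t$, of class $C^1$ in $(x,s)$, a constant multiple of $s$ for small $s$, satisfies $|\partial_xg|\le C_0(1+s)$ for some $C_0$, and
\begin{equation}\label{r1}
\nu\lambda(s)\le\partial_sg(x,t,s)\le L\lambda(s)(1+\ell(s))^{q-p}.
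\end{equation}
\end{definition}
No estimate will depend on $\tilde\mu$, $K$ or $C_0$. For regular profiles, the counterpart of $\eqref{ref}_2$ is
\begin{equation}\label{r2}
|g(x_1,t,s)-g(x_2,t,s)|\le\gamma(t)|x_1-x_2|^\alpha(1+\ell(s))^{q-1}.
\end{equation}

The quotient $s\lambda'/\lambda$ lies between $0$ and $p-2>-1$. Hence $s\lambda(s)$ is increasing, $\lambda(s)\approx\lambda(s')$ when $s\approx s'$, and $\int_0^s\lambda\approx s\lambda(s)$. Moreover
\begin{equation}\label{ell}
1\le\ell(s)\le3s,\qquad s\lambda(s)\ge1/3,\qquad\ell(s)^p\le9\Phi(s)\qquad\mbox{for }s\ge1.
\end{equation}
The eigenvalues of $\partial_za$ are $\partial_sg$ and $h:=g/s$, and $h$ satisfies the bounds in \eqref{r1} up to constants. On one quarter of the segment $[z_1,z_2]$ we have $|z|\approx|z_1|+|z_2|$, so Taylor's formula gives
\begin{equation}\label{mon}
G(|z_2|)-G(|z_1|)-a(z_1)\cdot(z_2-z_1)\gtrsim W(z_1,z_2),\qquad(a(z_1)-a(z_2))\cdot(z_1-z_2)\gtrsim W(z_1,z_2).
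\end{equation}
Distinguishing whether or not $|z_2|\le2|z_1|$, respectively $|z_2|\le|z_1|/2$, we also find for all $k>0$
\begin{align}
\lambda(|z_1|)|z_1||z_1-z_2|&\lesssim\Phi(|z_1|)+W(z_1,z_2),\label{e1}\\
\Phi(|z_1|)\mathbf 1_{\{|z_1|>2k\}}&\lesssim W(z_1,z_2)+\Phi(|z_2|)\mathbf 1_{\{|z_2|>k\}}.\label{e2}
\end{align}

A system with a regular profile is qualitatively uniformly parabolic, and its solutions on $Q=B\times I$ are understood in $C(\bar I;L^2)\cap L^2(I;W^{1,2})$. Let $u_0$ be in this class, with $\partial_tu_0\in L^2(I;W^{-1,2})+L^1(I;L^2)$. By monotone operator theory \cite{lio}, there is a unique solution $w$ with $w=u_0$ on $\partial_{par}Q$, and $w-u_0$ is an admissible test function. For every unit vector $e\in\R^N$, the function $e\cdot w$ solves the scalar equation $\partial_tY=\diver(h(|Dw|)DY)$. Therefore
\begin{equation}\label{max}
|u_0|\le\omega\ \mbox{ in }Q\quad\Longrightarrow\quad|w|\le\omega\ \mbox{ in }Q.
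\end{equation}

\begin{lemma}\label{cacc}
Let $w$ solve a system with a regular profile $g$ in a cylinder $Q$. Away from $\partial_{par}Q$, the map $Dw$ is bounded and $D^2w$ is square integrable. Set $v:=|Dw|$, and let $\lambda_-$ and $\lambda_+$ be the smaller and the larger of $h(x,t,v)$, $\partial_sg(x,t,v)$. For $k>0$, $m\ge1$ and $\varphi$ the square of a cut-off function,
\begin{multline}\label{en}
\sup_t\int\varphi(v-k)_+^{m+2}\dx+\int_Q\varphi(v-k)_+^m\lambda_-|D^2w|^2\dy\\
\le c(m)\int_{\{v>k\}}\varphi v^m\frac{|\partial_xg|^2}{\lambda_-}\dy+c(m)\int_Qv(v-k)_+^{m+1}\Big(\lambda_+\frac{|D\varphi|^2}{\varphi}+|\partial_t\varphi|\Big)\dy .
\end{multline}
If $g$ does not depend on $x$, then $(v-k)_+^2$ is a subsolution for $\partial_t-\diver(\A D\,\cdot\,)$, where $\A$ is symmetric, has eigenvalues in $[\lambda_-,\lambda_+]$ on $\{v>k\}$, and is the identity elsewhere.
\end{lemma}
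\begin{proof}
Difference quotients give $D^2w\in L^2$ away from $\partial_{par}Q$, and
\[
\partial_tD_lw=\sum_iD_i\big(hD_{li}w+\partial_sh\,D_lv\,D_iw+\partial_{x_l}h\,D_iw\big).
\]
Let $S_{il}:=D_iw\cdot D_lw/v^2$, so that $0\le S\le{\rm Id}$, and put
\[
\A:=h\,({\rm Id}-S)+\partial_sg\,S,\qquad\mathcal Q:=h\,(|D^2w|^2-|Dv|^2)+\partial_sg\,|Dv|^2\ge\lambda_-|D^2w|^2 .
\]
Let $\psi\ge0$ be Lipschitz, nondecreasing and eventually constant, and let $\Psi(s):=\int_0^s\tau\psi(\tau)\dd\tau$. We multiply by $\psi(v)D_lw$, sum over $l$ and use $v\,\partial_sh=\partial_sg-h$. In the sense of distributions,
\begin{equation}\label{id}
\partial_t\Psi(v)-\diver\big[\psi v(\A Dv+S\partial_xg)\big]+\psi'v(\A Dv+S\partial_xg)\cdot Dv+\psi\,(\mathcal Q+\partial_xg\cdot Dv)=0 .
\end{equation}
First take $\psi=\min\{\max\{v,1\},M\}^j$ with $j\ge0$. Since the system is uniformly parabolic and $|\partial_xg|\le C_0(1+v)$, testing \eqref{id} with $\zeta^2$, where $\zeta$ is a cut-off function, gives
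\[
\sup_t\int\zeta^2\Psi\dx+\int_Q\zeta^2\psi|Dv|^2\dy\le C(1+j)\int_Q(\zeta^2+|D\zeta|^2+|\partial_t\zeta|)\psi(1+v)^2\dy
\]
with $C$ independent of $j$ and $M$. Letting $M\to\infty$ at each step of Moser's iteration, we see that $v$ is bounded away from $\partial_{par}Q$. Thus \eqref{id} holds for every locally Lipschitz $\psi$.

Now take $\psi=(v-k)_+^m$ and test with $\varphi$. By Young's inequality, on $\{v>k\}$,
\[
\psi v|(\A Dv+S\partial_xg)\cdot D\varphi|\le\frac{\varphi\psi'v}{2}\Big(\A Dv\cdot Dv+\frac{|\partial_xg|^2}{\lambda_-}\Big)+\lambda_+\frac{\psi^2v}{\psi'}\frac{|D\varphi|^2}{\varphi}.
\]
The two remaining terms containing $\partial_xg$ are absorbed by $\psi'v\A Dv\cdot Dv$ and $\psi\mathcal Q$, at the cost of $c(\psi+v\psi')|\partial_xg|^2/\lambda_-$. This proves \eqref{en}. The last claim is \eqref{id} with $\psi=(1-k/v)_+$, for which $\Psi=(v-k)_+^2/2$.
\end{proof}

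\subsubsection*{On mollification}
The next lemma adapts to general profiles the argument that excludes the Lavrentiev phenomenon for bounded maps, cf. \cite{cm,bgs}.

\begin{lemma}\label{jen}
Assume \eqref{ref}. Let $\rho_\eps$ be $\phi_\eps$ or $\phi_\eps*\phi_\eps$, let $B_{2\eps}(x)\subset\Omega$ and $0\le v\in L^1(\Omega)$. If $0\le s\le(v*\rho_\eps)(x)$, then
\begin{equation}\label{j1}
G(x,t,s)\le\big(G(\cdot,t,v)*\rho_\eps\big)(x)+c\gamma(t)\eps^\alpha(1+s)^q .
\end{equation}
If in addition \eqref{pq} or \eqref{pqe} holds, $u$ is a weak solution, $\Omega'\Subset\Omega$, and $0\le s_\eps\le\min\{C/\eps,|Du|*\rho_\eps\}$, then $G(s_\eps)$ and $g(|Du|)s_\eps$ are equi-integrable on $\Omega'\times(0,T)$ as $\eps\to0$.
\end{lemma}
\begin{proof}
Since $G$ increases in $s$, we may multiply $v$ by a constant in $[0,1]$ and assume $(v*\rho_\eps)(x)=s$. For $x'\in B_{2\eps}(x)$, convexity and $\eqref{ref}_2$ give
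\begin{align*}
G(x',t,v(x'))&\ge G(x',t,s)+g(x',t,s)(v(x')-s)\\
&\ge G(x,t,s)+g(x,t,s)(v(x')-s)-c\gamma\eps^\alpha(1+s)^{q-1}(s+v(x')).
\end{align*}
Averaging yields \eqref{j1}. Next, $q-p/d'\le\alpha$ and $s_\eps\le C/\eps$, so $\gamma\eps^\alpha(1+s_\eps)^q$ is bounded by a multiple of $\gamma(1+|Du|*\rho_\eps)^{p/d'}$. This function and $G(|Du|)*\rho_\eps$ converge in $L^1$, hence $G(s_\eps)$ is equi-integrable. Finally $g(|Du|)s_\eps\le g(|Du|)|Du|+G(s_\eps)$ by convexity.
\end{proof}

\section{Higher integrability for regular systems}\label{high}
Here and in Sections \ref{inf}--\ref{hol} we work in the following setting:
\begin{equation}\label{set}
\begin{cases}
\ g\mbox{ is regular and satisfies \eqref{r2}, \eqref{gamma}, and either \eqref{pq} or \eqref{pqe} holds,}\\
\ u\mbox{ solves \eqref{sys} in }Q_\rr,\quad\rr\le1,\quad|u|\le\omega,\quad\omega>0,\quad\Theta:=(1+\omega)/\rr .
\end{cases}
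\end{equation}

\begin{proposition}\label{p1}
Assume \eqref{set} and let $\sigma\ge1$. In case \eqref{pqe}, assume also that $\omega$ does not exceed a suitable positive constant depending on $(\data,\sigma)$. Then
\begin{equation}\label{tail}
|Q_{\rr/2}\cap\{|Du|>k\}|\le c\,\Theta^\beta k^{-\sigma}\quad\mbox{for all }k\ge1,
\end{equation}
with $c\equiv c(\data,\sigma)$ and $\beta\equiv\beta(p,q,\alpha,d,\sigma)$.
\end{proposition}

The proof takes five steps. We write
\[
\T(k,\tau):=\int_{Q_\tau\cap\{|Du|>k\}}\Phi(|Du|)\dy,\qquad\theta:=\frac{q-p}{\alpha},\qquad\delta:=1-\theta-\frac p{\alpha d}.
\]
Thus $\theta\in[0,1]$, while $\delta\in(0,1)$ under \eqref{pq} and $\delta=0$ under \eqref{pqe}.

\subsubsection*{Step 1: Energy bound}
Let $\bar q:=\max\{q,2\}$. By \eqref{r1}, $g(s)\lesssim(1+s)^{\bar q-1}$, whence $g(s)^{\bar q'}\lesssim1+g(s)s$. We test the system with $\zeta^{\bar q}u$, where $\zeta$ is a cut-off function in $Q_\rr$ equal to one on $Q_{3\rr/4}$. Young's inequality and $\Phi(s)\lesssim g(s)s$ give
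\begin{equation}\label{t0}
\T(0,3\rr/4)\le c\,\Theta^{\bar q}.
\end{equation}

\subsubsection*{Step 2: Smoothing the coefficients at large gradients}
We claim that there is $\eta_0\equiv\eta_0(\data)\in(0,1)$ with the following property. For all $k\ge1$ and $\eta\in(0,\eta_0]$ there is a regular profile $\tilde g$, with constants $\nu/2$ and $2L$ in \eqref{r1}, such that
\begin{align}
|\tilde g-g|&\le c\eta\,\lambda(s)s\,\mathbf 1_{\{s>k\}}&&\mbox{for }s\ge0,\label{s1}\\
|\partial_x\tilde g|^2&\le c\,\eta^{-2/\alpha}k^{-2\delta}\gamma(t)^{2/\alpha}\Phi(s)^{2-\frac2{\alpha d}}&&\mbox{for }s\ge2k.\label{s2}
\end{align}

The kernels $D\phi_r$ and $\partial_r\phi_r$ have mean zero. So \eqref{r2} gives, for $s\ge1$ and all $r>0$,
\begin{equation}\label{s3}
|[g]_r-g|+r|\partial_x[g]_r|+r|\partial_r[g]_r|\le c\gamma r^\alpha\ell^{q-1}.
\end{equation}
We choose the radius as a function of the level:
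\[
r=r(t,s):=\Big(\frac\eta{\gamma(t)}\Big)^{1/\alpha}s^{-\theta}.
\]
By \eqref{ell}, the right-hand side of \eqref{s3} is then $c\eta s^{p-q}\ell^{q-1}\le c\eta\lambda(s)s$. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$, and define
\[
\tilde g(x,t,s):=(1-\chi(s/k))\,g(x,t,s)+\chi(s/k)\,[g(\cdot,t,s)]_{r(t,s)}(x).
\]
Then \eqref{s1} holds, and
\[
\partial_s\tilde g=\big\{(1-\chi)\partial_sg+\chi[\partial_sg]_r\big\}-\chi\frac{\theta r}{s}\partial_r[g]_r+\frac{\chi'}{k}([g]_r-g).
\]
The term in braces is an average of values of $\partial_sg(\cdot,t,s)$, so it satisfies the bounds in \eqref{r1}. The other two terms are at most $c\eta\lambda(s)$ in modulus, because $s\le2k$ where $\chi'\ne0$. Thus \eqref{r1} holds with $\nu/2$ and $2L$ if $\eta_0$ is small. The qualitative requirements of Definition \ref{d2} are inherited from $g$.

For $s\ge2k$, \eqref{s3} gives $|\partial_x\tilde g|\le c\eta^{-1/\alpha}\gamma^{1/\alpha}s^{\theta(1-\alpha)}\ell^{q-1}$. Since $\theta(1-\alpha)+\delta\le1$ and $\ell\le3s$,
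\[
s^{\theta(1-\alpha)}\ell^{q-1}\le k^{-\delta}s^{\theta(1-\alpha)+\delta}\ell^{q-1}\le3k^{-\delta}s\,\ell^{\,q-2+\theta(1-\alpha)+\delta}=3k^{-\delta}s\,\ell^{\,p-1-\frac p{\alpha d}}.
\]
Squaring and using $\ell^p\le9\Phi$ and $\alpha d>2$, we get \eqref{s2}.

\subsubsection*{Step 3: Systems that are differentiable at large gradients}
We claim that for every $m\ge1$ there are $\eps_m\in(0,1)$ and $c_m$, depending on $(\data,m)$, such that the following holds. Let $0<\tau_1<\tau_2\le1$ and
\begin{equation}\label{h1}
k\ge\max\{1,\omega^2(\tau_2-\tau_1)^{-2}\}.
\end{equation}
Let $\tilde g$ be a regular profile with constants $\nu/2$, $2L$, and suppose that for some $f\ge0$
\begin{equation}\label{h2}
|\partial_x\tilde g|^2\le\Phi(s)\left[\eps_m\omega^{-2}\Phi(s)+f(t)\right]\quad\mbox{for }s\ge2k,\qquad\|f\|_{1}:=\int_{t_0-\tau_2^2}^{t_0}f\dd t\le\eps_m .
\end{equation}
If $w$ solves the corresponding system in $Q_{\tau_2}$ and $|w|\le\omega$, then, with $v:=|Dw|$ and $\Sigma:=Q_{\tau_2}\cap\{v>2k\}$,
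\begin{equation}\label{rh}
\int_{Q_{\tau_1}\cap\Sigma}v^{m+2}\Phi(v)\dy\le c_mk^{m+2}\Big(\int_\Sigma\Phi(v)\dy+\omega^2\|f\|_1\Big).
\end{equation}

In this step constants may depend on $m$. Let $\zeta$ be a cut-off function in $Q_{\tau_2}$, equal to one on $Q_{\tau_1}$, with $|D\zeta|^2+|\partial_t\zeta|\le c(\tau_2-\tau_1)^{-2}$. Let $\varphi:=\zeta^{2m+4}$. By \eqref{h1},
\begin{equation}\label{cut}
\omega^2\big(|D\varphi|^2/\varphi+|\partial_t\varphi|\big)\le ck\zeta^{2m+2}.
\end{equation}
Consider the finite quantities
\begin{gather*}
I:=\int_\Sigma(\zeta^2v)^{m+2}\Phi(v)\dy,\qquad J:=k\int_\Sigma(\zeta^2v)^{m+1}\Phi(v)\dy,\qquad P:=k^{m+2}\int_\Sigma\Phi(v)\dy,\\
\mathcal E:=\sup_t\int\varphi(v-2k)_+^{m+2}\dx+\int_\Sigma\varphi(v-2k)^m\lambda(v)|D^2w|^2\dy .
\end{gather*}
On $\Sigma$ we have $\lambda_-\gtrsim\lambda(v)$. Since $q\le p+1$, \eqref{ell} also gives $1+\lambda_+\lesssim v\lambda(v)$. We use \eqref{en} at level $2k$, together with \eqref{h2} and \eqref{cut}:
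\[
\mathcal E\le c\eps_m\omega^{-2}I+c\int_\Sigma f\varphi v^{m+2}\dy+c\omega^{-2}J\le c\omega^{-2}(\eps_mI+J)+c\|f\|_1(\mathcal E+k^{m+2}).
\]
For $\eps_m$ small it follows that
\begin{equation}\label{a1}
\omega^2\mathcal E\le c\eps_mI+cJ+c\omega^2k^{m+2}\|f\|_1 .
\end{equation}

We now use the bound on $w$. The function $\Xi(s):=\lambda(s)(s-3k)_+^{m+2}$ satisfies $\Xi+s|\Xi'|\le c\lambda(s)s^{m+2}\mathbf 1_{\{s>3k\}}$. We integrate by parts in space, then apply the Cauchy--Schwarz inequality and \eqref{cut}:
\begin{align*}
\int\varphi\,\Xi(v)v^2\dy&=-\int w\cdot\diver(\varphi\,\Xi(v)Dw)\dy\\
&\le c\omega\int_{\{v>3k\}}\lambda(v)\left(\varphi v^{m+2}|D^2w|+|D\varphi|v^{m+3}\right)\dy\le cI^{1/2}(\omega^2\mathcal E+J)^{1/2}.
\end{align*}
Splitting $\Sigma$ at the level $4k$ gives $I\le c\int\varphi\,\Xi(v)v^2\dy+cP$. Hence $I\le c(\omega^2\mathcal E+J+P)$, and by \eqref{a1}
\[
I\le c\eps_mI+cJ+cP+c\omega^2k^{m+2}\|f\|_1 .
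\]
By Young's inequality, $cJ\le I/4+c'P$. Choosing $\eps_m$ so that $c\eps_m\le1/4$, we obtain \eqref{rh}.

\subsubsection*{Step 4: Comparison}
Let $0<\tau_1<\tau_2\le\rr$, let $k$ satisfy \eqref{h1}, and let $\tilde g$ be the profile of Step 2, with vector field $\tilde a$. Suppose that \eqref{h2} holds. Let $w$ solve
\[
\partial_tw-\diver\tilde a(x,t,Dw)=0\ \mbox{ in }Q_{\tau_2},\qquad w=u\ \mbox{ on }\partial_{par}Q_{\tau_2}.
\]
By \eqref{max}, $|w|\le\omega$. We test the difference of the two systems with $u-w$. By \eqref{mon}, \eqref{s1} and \eqref{e1},
\[
\int_{Q_{\tau_2}}W(Du,Dw)\dy\le c\int_{Q_{\tau_2}}|\tilde a(Du)-a(Du)||Du-Dw|\dy\le c\eta\,\T(k,\tau_2)+c\eta\int_{Q_{\tau_2}}W(Du,Dw)\dy .
\]
After decreasing $\eta_0(\data)$ we absorb the last term. Together with \eqref{e2}, this gives
\[
\int_{Q_{\tau_2}}W(Du,Dw)\dy\le c\eta\,\T(k,\tau_2),\qquad\int_{Q_{\tau_2}\cap\{|Dw|>2k\}}\Phi(|Dw|)\dy\le c\,\T(k,\tau_2).
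\]
Let $A\ge2$. Applying \eqref{e2} once more, at level $Ak$,
\[
\T(2Ak,\tau_1)\le c\eta\,\T(k,\tau_2)+\frac{c}{(Ak)^{m+2}}\int_{Q_{\tau_1}\cap\{|Dw|>2k\}}|Dw|^{m+2}\Phi(|Dw|)\dy .
\]
Now \eqref{rh} yields
\begin{equation}\label{key}
\T(2Ak,\tau_1)\le\left(c_*\eta+c_mA^{-m}\right)\T(k,\tau_2)+c_mA^{-m}\omega^2\|f\|_1,
\end{equation}
where $c_*\equiv c_*(\data)$ and $c_m\equiv c_m(\data,m)$ do not depend on $\eta$, $A$ or $k$.

\subsubsection*{Step 5: Iteration}
Let $\rr_i:=(2^{-1}+2^{-i-2})\rr$ and $k_{i+1}:=2A_ik_i$, where $k_0\ge64\Theta^2$ and $2\le A_i\le k_i/2$ are chosen below. Then $k_i\ge4^ik_0$, so \eqref{h1} holds for $(k,\tau_1,\tau_2)=(k_i,\rr_{i+1},\rr_i)$. Put $Z_i:=k_i^{2\sigma}\T(k_i,\rr_i)$. If \eqref{h2} holds with $\eta=\eta_i$ and $f=f_i$, then \eqref{key} reads
\begin{equation}\label{z}
Z_{i+1}\le(2A_i)^{2\sigma}\left(c_*\eta_i+c_mA_i^{-m}\right)Z_i+c_m(2A_ik_i)^{2\sigma}A_i^{-m}\omega^2\|f_i\|_1 .
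\end{equation}

\emph{Under \eqref{pq}} we take
\[
\iota:=\frac{\alpha\delta}{8\sigma},\qquad m:=2\sigma+\frac{2\sigma+1}{\iota},\qquad\eta_i:=k_i^{-\alpha\delta/2},\qquad A_i:=k_i^{\iota},\qquad k_0:=C_1\Theta^{2/\delta}.
\]
By \eqref{s2} and Young's inequality with exponent $\alpha d/2$, we have $|\partial_x\tilde g|^2\le ck_i^{-\delta}\Phi(\Phi+\gamma^d)$ for $s\ge2k_i$. If $C_1\equiv C_1(\data,\sigma)$ is large, then $\eta_i\le\eta_0$, $2\le A_i\le k_i/2$, and \eqref{h2} holds with $f_i:=ck_i^{-\delta}\gamma^d$. Moreover $A_i^{2\sigma}\eta_i=k_i^{-\alpha\delta/4}$ and $(A_ik_i)^{2\sigma}A_i^{-m}=k_i^{-1}$. Enlarging $C_1$, we get from \eqref{z} that $Z_{i+1}\le Z_i/2+\omega^2$.

\emph{Under \eqref{pqe}} we take $m:=2\sigma+1$. We fix $A_i\equiv A\ge2$ so that $4^\sigma c_m/A\le1/4$, then $\eta_i\equiv\eta\le\eta_0$ so that $(2A)^{2\sigma}c_*\eta\le1/4$, and $k_0:=64A\Theta^2$. Now \eqref{s2} says that $|\partial_x\tilde g|^2\le c\eta^{-2/\alpha}\Phi^2$. Hence \eqref{h2} holds with $f_i=0$ as soon as $c\eta^{-2/\alpha}\omega^2\le\eps_m$, which is the smallness condition in the statement. Then $Z_{i+1}\le Z_i/2$.

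In both cases $Z_i\le Z_0+2\omega^2\le ck_0^{2\sigma}\Theta^{\bar q}$ by \eqref{t0}. If $k_i\le k\le k_{i+1}$, then $k\le k_i^2$, and so
\[
\T(k,\rr/2)\le Z_ik_i^{-2\sigma}\le ck_0^{2\sigma}\Theta^{\bar q}k^{-\sigma}.
\]
For $1\le k\le k_0$ the same bound follows from \eqref{t0}. Since $\Phi\ge1/3$ on $[1,\infty)$, Proposition \ref{p1} is proved.\qed

\section{Gradient estimates}\label{grad}
We first prove \eqref{est} in the setting \eqref{set}. We then show that every bounded weak solution is a limit of solutions of regular systems.

\subsection{Uniform $L^\infty$-estimates}\label{inf}
\begin{proposition}\label{p2}
Assume \eqref{set}, and $\omega\le\omega_0(\data)$ in case \eqref{pqe}. Then $\|Du\|_{L^\infty(Q_{\rr/4})}\le c\,\Theta^{\beta_1}$.
\end{proposition}

\subsubsection*{Step 1: Freezing}
Let $Q_r\equiv Q_r(y_0)\subset Q_\rr$, and let $M\ge1$ be such that $|Du|\le M$ in $Q_r$. Set $g_0(t,s):=g(x_0,t,s)$ for $s\le M$, and continue $g_0(t,\cdot)$ by its tangent line for $s>M$. This is a regular profile, with $K$ replaced by $\min\{K,M\}$. Let $w$ solve the corresponding system in $Q_r$, with $w=u$ on $\partial_{par}Q_r$. Put $\bar p:=\max\{p,2\}$ and $\alpha_0:=(\alpha-2/d)/(\bar p-1)>0$. We claim that for some $\varkappa\equiv\varkappa(n,q)\ge q$ and all $k\ge1$
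\begin{equation}\label{fr}
\Big(\fint_{Q_r}|Du-Dw|^2\dy\Big)^{\frac12}\le cM^\varkappa r^{\alpha_0},\qquad\sup_{Q_{r/2}}|Dw|\le k+cM^\varkappa\Big(\fint_{Q_r}(|Dw|-k)_+^2\dy\Big)^{\frac12}.
\end{equation}
For $s\ge1$, both $g_0/s$ and $\partial_sg_0$ lie between $1/(cM)$ and $cM^q$. So the second inequality follows from Lemmas \ref{cacc} and \ref{lin}(i).

For the first one, let $X:=|Du-Dw|$ and $Y:=(\fint_{Q_r}X^2\dy)^{1/2}$. The function $W$ associated with $g_0$ satisfies $W(Du,Dw)\ge(3M)^{-1}\min\{X^2,X^{\bar p}\}$. Testing with $u-w$ and using \eqref{mon} and \eqref{r2},
\[
\fint_{Q_r}\min\{X^2,X^{\bar p}\}\dy\le cM^qr^\alpha\fint_{Q_r}\gamma X\dy\le cM^qr^{\alpha-2/d}Y .
\]
For $\eps\in(0,1]$ we have $X^2\le\eps^2+\eps^{2-\bar p}\min\{X^2,X^{\bar p}\}$. The choice $\eps=r^{\alpha_0}$ gives $Y^2\le r^{2\alpha_0}+cM^qr^{\alpha_0}Y$, and \eqref{fr} follows.

\subsubsection*{Step 2: A pointwise bound}
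Let $y_0$ be a Lebesgue point of $Du$ with respect to backward cylinders. Let $r_j:=2^{-j}r$, and let $w_j$ be the solution of Step 1 in $Q_{r_j}$. Starting from $k_0\ge1$, define
\[
Y_j:=\Big(\fint_{Q_{r_j}}(|Du|-k_j)_+^2\dy\Big)^{\frac12},\qquad k_{j+1}:=k_j+cM^\varkappa\big(Y_j+cM^\varkappa r_j^{\alpha_0}\big),
\]
with $c$ as in \eqref{fr}. By \eqref{fr}, $|Dw_j|\le k_{j+1}$ in $Q_{r_{j+1}}$. There $(|Du|-k_{j+1})_+\le|Du-Dw_j|$, so $Y_{j+1}\le cM^\varkappa r_j^{\alpha_0}$. Since $\fint_{Q_{r_j}}|Du|\dy\le k_j+Y_j$, summing the increments gives
\begin{equation}\label{pw}
|Du(y_0)|\le k_0+cM^\varkappa Y_0+cM^{2\varkappa}r^{\alpha_0}.
\end{equation}

\subsubsection*{Step 3: Conclusion}
Let $\rr/4\le\tau_1<\tau_2\le\rr/2$ and $M:=4+\|Du\|_{L^\infty(Q_{\tau_2})}$, which is finite by Lemma \ref{cacc}. At almost every point of $Q_{\tau_1}$ we use \eqref{pw} with $k_0:=M/4$ and $r:=(\tau_2-\tau_1)M^{-2\varkappa/\alpha_0}$. We apply Proposition \ref{p1} with
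\[
\sigma:=2(\varkappa+1)+2\varkappa(n+2)/\alpha_0,
\]
which fixes $\omega_0$ in case \eqref{pqe}. It gives
\[
M^{2\varkappa}Y_0^2\le cM^{2\varkappa+2}r^{-n-2}\Theta^\beta M^{-\sigma}=c\,\Theta^\beta(\tau_2-\tau_1)^{-n-2}.
\]
Hence
\[
\|Du\|_{L^\infty(Q_{\tau_1})}\le\tfrac14\|Du\|_{L^\infty(Q_{\tau_2})}+c\,\Theta^{\beta/2}(\tau_2-\tau_1)^{-\frac{n+2}2}.
\]
Lemma \ref{iter} proves Proposition \ref{p2} with $\beta_1:=(\beta+n+2)/2$.\qed

\subsection{Uniform H\"older estimates}\label{hol}
The frozen systems are only measurable in time, and $\partial_sg_0$ has no uniform modulus of continuity. We therefore give a proof of the decay estimate that we need.

\begin{proposition}\label{p3}
Let $g_0(t,s)$ be a regular profile, and let $w$ solve the corresponding system in $Q_r$, with $|Dw|\le M$ and $M\ge1$. Then $E(w;Q_\tau)\le c(\tau/r)^\beta$ for $0<\tau\le r$, where $c$ and $\beta>0$ depend only on $n,N,\nu,L,p,q,M$.
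\end{proposition}

All constants in the proof have the dependence just stated. Note that $\partial_sg_0\approx(\tilde\mu+s)^{p-2}$ for $s\le M$.

\subsubsection*{Step 1: Normalization}
For $H\in(0,M]$ let $Q_\tau^H:=B_\tau\times(t_0-(\tilde\mu+H)^{2-p}\tau^2,t_0)$. Suppose that $|Dw|\le H$ in $Q_\tau^H\subset Q_r$. The map $w(x_0+\tau x,t_0+(\tilde\mu+H)^{2-p}\tau^2t)/(H\tau)$ solves in $Q_1$ the system with profile $g_0(\cdot,Hs)/(H(\tilde\mu+H)^{p-2})$. In Steps 2--4 we call this map $w$ and this profile $g$. Then $v:=|Dw|\le1$, Lemma \ref{cacc} remains valid by scaling, and
\begin{equation}\label{norm}
\min\{1,s^{p-2}\}\lesssim h(t,s),\ \partial_sg(t,s)\lesssim\max\{1,s^{p-2}\}\qquad\mbox{for }0<s\le1 .
\end{equation}
In particular $g$ is bounded on $[0,1]$, and $h$ is Lipschitz in $s\in[1/4,1]$, because $s\,\partial_sh=\partial_sg-h$.

\subsubsection*{Step 2: Small excess}
We claim that for some $\eps_1,\beta_0>0$
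\begin{equation}\label{small}
|(Dw)_{Q_{1/2}}|\ge\tfrac34,\quad E(w;Q_{1/2})\le\eps_1\qquad\Longrightarrow\qquad E(w;Q_\tau)\le c\tau^{\beta_0}\ \mbox{ for }\tau\le1 .
\end{equation}
It is enough to show that
\begin{equation}\label{dec}
|(Dw)_{Q_1}|\ge\tfrac12\quad\Longrightarrow\quad E(w;Q_\sigma)\le c\left(\sigma^{2\beta_0}+\sigma^{-n-2}E^\kappa\right)E\quad\mbox{for }\sigma\le\tfrac14,
\end{equation}
where $E:=E(w;Q_1)\le1$ and $\kappa>0$. Indeed, \eqref{dec} can be rescaled to every $Q_\tau$. If first $\sigma$ and then $\eps_1$ are small, the excess decreases by the factor $\sigma^{\beta_0}$ from $Q_{\sigma^j/2}$ to $Q_{\sigma^{j+1}/2}$. The means move by at most $c\sqrt{\eps_1}\le1/4$ in total, so the iteration never stops.

To prove \eqref{dec}, let $\xi:=(Dw)_{Q_1}$, $e:=\xi/|\xi|$ and $h_0(t):=h(t,|\xi|)$. Let $\hat g(t,\cdot)$ equal $g(t,\cdot)$ on $[1/4,1]$, continued to $\R$ by its tangent lines. Writing $z=(e\cdot z)e+z^\perp$, define
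\[
\hat a(t,z):=\hat g(t,e\cdot z)e+h_0(t)z^\perp .
\]
The eigenvalues of $\partial_z\hat a$ are comparable to one. Moreover
\begin{equation}\label{quad}
|a(t,z)-\hat a(t,z)|\le c|z-\xi|^2\quad\mbox{for }|z|\le1 .
\end{equation}
This is clear if $|z-\xi|\ge1/4$. Otherwise $e\cdot z\in[1/4,1]$ and
\[
a-\hat a=\big(h(|z|)-h(e\cdot z)\big)(e\cdot z)e+\big(h(|z|)-h(|\xi|)\big)z^\perp,
\]
where $0\le|z|-e\cdot z\le c|z^\perp|^2$ and $|z^\perp|\le|z-\xi|$. So \eqref{quad} follows from the Lipschitz continuity of $h$.

The map $w-\xi x$ solves a linear system with coefficients $\int_0^1\partial_za(t,\xi+\tau(Dw-\xi))\dd\tau$. Their eigenvalues are comparable to one, by \eqref{norm}, $|\xi|\ge1/2$ and $p>1$. Let $\hat w$ solve $\partial_t\hat w=\diver\hat a(t,D\hat w)$ in $Q_{1/2}$, with $\hat w=w$ on $\partial_{par}Q_{1/2}$. By \eqref{quad}, $|Dw-\xi|\le2$ and Lemma \ref{lin}(iv),
\begin{equation}\label{cmp}
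\int_{Q_{1/2}}|Dw-D\hat w|^2\dy\le c\int_{Q_{1/2}}|Dw-\xi|^4\dy\le cE^{1+\kappa}.
\end{equation}
Set $Y:=e\cdot D\hat w$. Then
\begin{equation}\label{hat}
\partial_t\hat w-h_0(t)\Delta\hat w=\diver F,\qquad F:=\big(\hat g(t,Y)-h_0(t)Y\big)e .
\end{equation}
Difference quotients give $D^2\hat w\in L^2$ away from the parabolic boundary. Applying the operator $e\cdot D$ to \eqref{hat}, we see that $Y$ solves the uniformly parabolic scalar equation
\[
\partial_tY=\diver\big((h_0({\rm Id}-S)+\partial_s\hat g(t,Y)S)DY\big),\qquad0\le S:=e^{\top}e\le{\rm Id}.
\]
By Lemma \ref{lin}(iii), applied to $Y-|\xi|$, and by \eqref{cmp}, the $C^{0,\beta_0}$-seminorm of $F(\cdot,t)$ in $Q_{1/4}$ is at most $cE^{1/2}$. Lemma \ref{lin}(v) then gives $E(\hat w;Q_\sigma)\le c\sigma^{2\beta_0}E$. Together with \eqref{cmp}, this proves \eqref{dec}.

\subsubsection*{Step 3: The nondegenerate alternative}
We claim that the hypotheses of \eqref{small} hold if
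\begin{equation}\label{alt}
|Q_1\cap\{v\le1-\eps_2\}|\le\eps_2
\end{equation}
and $\eps_2\in(0,1/4)$ is small enough. For $\sigma\in(0,3/8]$, inequality \eqref{en} with $m=1$ and $k=1-2\sigma$ gives
\[
\int_{Q_{1/2}\cap\{v>1-\sigma\}}|D^2w|^2\dy\le c\sigma .
\]
Using this with $\sigma=\eps_2$ and with $\sigma=3/8$, together with \eqref{alt}, we get $\int_{Q_{1/2}\cap\{v>5/8\}}|D^2w|\dy\le c\sqrt{\eps_2}$. Let $\chi$ be Lipschitz with values in $[0,1]$, $\chi=0$ on $[0,5/8]$ and $\chi=1$ on $[3/4,1]$. For both $Z=Dw$ and $Z=a(t,Dw)$ it follows that
\begin{equation}\label{zz}
\int_{Q_{1/2}}\big(|D(\chi(v)Z)|+|Z-\chi(v)Z|\big)\dy\le c\sqrt{\eps_2}.
\end{equation}
Let $\xi(t):=\int Dw(x,t)\phi_{1/2}(x)\dx$. Poincar\'e's inequality on time slices and \eqref{zz} give $\int_{Q_{1/2}}|Dw-\xi(t)|\dy\le c\sqrt{\eps_2}$. By the system, the $l$-th column of $\xi'(t)$ is $\int a(t,Dw)DD_l\phi_{1/2}\dx$. So \eqref{zz} and an integration by parts give $\int_{-1/4}^0|\xi'|\dd t\le c\sqrt{\eps_2}$. Thus $Dw$ is within $c\sqrt{\eps_2}$ of a constant in $L^1(Q_{1/2})$. Since $v\le1$ and \eqref{alt} holds, the claim follows.

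\subsubsection*{Step 4: The degenerate alternative}
Suppose that \eqref{alt} fails. By Lemma \ref{cacc} and \eqref{norm}, $Y:=\frac9{16}-(v-\frac14)_+^2$ is a nonnegative supersolution of a uniformly parabolic equation. If $\sigma_0\equiv\sigma_0(n,\eps_2)$ is small, then $Y\ge\eps_2$ on a subset of $B_{1-\sigma_0}\times(\sigma_0-1,-\sigma_0)$ of measure at least $\eps_2/2$. Lemma \ref{lin}(ii) provides a constant $\vartheta\in[1/2,1)$ such that $v\le\vartheta$ in $Q_{\sigma_0}$.

\subsubsection*{Step 5: Iteration}
We return to the original variables. Let $H_i:=\vartheta^iM$ and $\tau_i:=(2^{-p}\sigma_0)^i\tau_0$, where $\tau_0\approx r$ is such that $Q_{\tau_0}^{H_0}\subset Q_r$. Then $Q_{\tau_{i+1}}^{H_{i+1}}\subset Q_{\sigma_0\tau_i}^{H_i}$. We normalize successively on the cylinders $Q_{\tau_i}^{H_i}$, and call $i_0\le\infty$ the first index for which \eqref{alt} holds. By Step 4, $|Dw|\le H_i$ in $Q_{\tau_i}^{H_i}$ for $i\le i_0$.

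Let $\kappa_i:=2^{-pi}/c$, with $c$ so large that $\kappa_i^2\le(\tilde\mu+H_i)^{2-p}\le\kappa_i^{-2}$. Then $Q_\tau\subset Q_{\tau/\kappa_i}^{H_i}$, and the ratio of their measures is at most $\kappa_i^{-n-4}$. Hence
\[
E(w;Q_\tau)\le M^2\vartheta^{2i}\quad\mbox{for }\tau\le\kappa_i\tau_i,\ i\le i_0 .
\]
The sequence $\kappa_i\tau_i/r$ is geometric. This proves the assertion when $i_0=\infty$, and for $\tau\ge\kappa_{i_0}\tau_{i_0}$ otherwise. For $\tau<\kappa_{i_0}\tau_{i_0}$, Steps 2--3 give in addition $E(w;Q_\tau)\le c^{i_0+1}(\tau/r)^{\beta_0}$. A weighted geometric mean of this bound and of $M^2\vartheta^{2i_0}$ eliminates $i_0$ and proves Proposition \ref{p3}.\qed

\medskip
We can now prove the second estimate in \eqref{est} under the assumptions of Proposition \ref{p2}. Let $M:=1+\|Du\|_{L^\infty(Q_{\rr/4})}$, let $Q_r$ have center in $Q_{\rr/6}$ and radius $r\le\rr/12$, and let $w$ be as in \eqref{fr}. By \eqref{fr}, $|Dw|\le cM^{2\varkappa}$ in $Q_{r/2}$. Proposition \ref{p3} and \eqref{fr} give
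\[
E(u;Q_\tau)\le C(\tau/r)^\beta+C(r/\tau)^{n+2}r^{2\alpha_0}\quad\mbox{for }\tau\le r/2,
\]
with $C,\beta$ depending on $(\data,\omega,\rr)$. Taking $2\tau=r^{1+\alpha_0/(n+2)}$, we find $E(u;Q_\tau)\le C\tau^{2\beta_2}$ for some $\beta_2>0$ and all small $\tau$. Campanato's characterization of H\"older spaces completes the proof of \eqref{est} for regular systems.

\subsection{Proof of Theorems \ref{t1} and \ref{t2}}
Let $u$ be a weak solution. Subtracting a constant, we assume $|u|\le\omega$ in $Q_{2\rr}$. We write $Q_\rr=B_\rr\times I$ and $F:=a(x,t,Du)\in L^1(\Omega_T)$.

\subsubsection*{Step 1: Approximating profiles}
We extend $g$ from $\bar B_{3\rr/2}$ to all $x\in\R^n$ by means of the nearest point projection. For $j\ge2$, let $\bar g_j(x,t,\cdot)$ be the odd function with
\[
\partial_s\bar g_j=\nu(\mu+1/j)^{p-2}\ \mbox{ on }(0,1/j),\qquad\partial_s\bar g_j=\partial_sg\ \mbox{ on }(1/j,j),\qquad\partial_s\bar g_j=\nu(\mu+j)^{p-2}\ \mbox{ on }(j,\infty).
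\]
Let $g_j$ be its mollification in $(x,s)$ with a radial kernel of radius $1/(2j)$. For $s>1/j$, the function $\bar g_j(x,t,s)$ differs from $g(x,t,\min\{s,j\})-g(x,t,1/j)$ by a term independent of $x$. So $g_j$ is regular and satisfies \eqref{r2}, with $\tilde\mu=\mu+1/j$, $K=j$, and with $\nu,L,\gamma$ multiplied by constants depending only on $p,q$. Furthermore $g_j\lesssim(1+s)^{\bar q-1}$, and $g_j\to g$ locally uniformly in $(x,s)$ for a.e. $t$. We denote by $a_j,G_j,W_j$ the objects associated with $g_j$. From now on, $W(z_1,z_2):=(\mu+|z_1|+|z_2|)^{p-2}|z_1-z_2|^2$.

\subsubsection*{Step 2: Approximating Cauchy--Dirichlet problems}
Fix $\eps\in(0,\rr/8)$ and let $\bar u:=[u]_\eps$. Then $|\bar u|\le\omega$, $|D\bar u|\le c\omega/\eps$ and $\partial_t\bar u=\diver[F]_\eps\in L^1(I;L^\infty(B_\rr))$. Let $u_j$ solve
\[
\partial_tu_j-\diver a_j(x,t,Du_j)=0\ \mbox{ in }Q_\rr,\qquad u_j=\bar u\ \mbox{ on }\partial_{par}Q_\rr .
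\]
By \eqref{max}, $|u_j|\le\omega$. So $u_j$ satisfies \eqref{est} uniformly in $j$ and $\eps$, as well as the analogous estimates on all subcylinders. Testing with $u_j-\bar u$ and using \eqref{mon},
\[
\int_{Q_\rr}\Big[G_j(|Du_j|)+\frac1cW_j(Du_j,D\bar u)\Big]\dy\le\int_{Q_\rr}\big[G_j(|D\bar u|)-(u_j-\bar u)\cdot\diver[F]_\eps\big]\dy .
\]
The right-hand side is bounded in $j$. Hence $u_j-\bar u$ is bounded in $L^{p_0}(I;W_0^{1,p_0}(B_\rr))$, where $p_0:=\min\{p,2\}$. Along a subsequence, $u_j$ converges weakly$^*$ in $L^\infty$ to a map $U=U_\eps$, and $Du_j\to DU$ locally uniformly. The map $U$ satisfies \eqref{est} and $|U|\le\omega$, and $U-\bar u$ vanishes on the lateral boundary. We extend $U$ by $\bar u$ outside $B_\rr$. Set
\[
X_\eps:=\int_{Q_\rr}W(DU,D\bar u)\dy,\qquad Q':=B_{\rr+\eps}\times I,\qquad Q'':=B_{\rr+2\eps}\times I.
\]
We apply Fatou's lemma, integrate by parts and move the mollifier onto $U-\bar u$:
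\begin{equation}\label{vi}
\int_{Q_\rr}G(|DU|)\dy+\frac{X_\eps}c\le\int_{Q_\rr}G(|D\bar u|)\dy+\int_{Q'}F\cdot\big(D[U]_\eps-D[\bar u]_\eps\big)\dy<\infty .
\end{equation}

\subsubsection*{Step 3: Convergence}
We show that $X_\eps\to0$. By convexity, $F\cdot(D[U]_\eps-Du)\le G(|D[U]_\eps|)-G(|Du|)$. By \eqref{j1},
\[
\int_{Q'}G(|D[U]_\eps|)\dy\le\int_{Q''}G(|DU|)\dy+cR_\eps,\qquad R_\eps:=\int_{Q'}\gamma\eps^\alpha(1+|D[U]_\eps|)^q\dy .
\]
We insert both inequalities in \eqref{vi}. The integral of $G(|DU|)$ over $Q_\rr$ cancels, and
\[
\frac{X_\eps}c\le\int_{Q''}G(|D\bar u|)\dy-\int_{Q'}G(|Du|)\dy+\int_{Q'}F\cdot(Du-D[\bar u]_\eps)\dy+cR_\eps .
\]
By Lemma \ref{jen} and Vitali's theorem, the sum of the three integrals tends to zero.

It remains to estimate $R_\eps$. Let $\vartheta_\eps:=\eps^\alpha(1+\omega/\eps)^{q-p/d'}$. If $|z_1|\ge2(1+|z_2|)$, then $|z_1|^p\lesssim W(z_1,z_2)$. Therefore
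\[
1+|D[U]_\eps|\lesssim\min\{1+\omega/\eps,\ s_1+s_2\},\qquad s_1:=1+|Du|*\phi_\eps*\phi_\eps,\quad s_2:=[W(DU,D\bar u)^{1/p}]_\eps,
\]
and so
\[
R_\eps\le c\int_{Q'}\gamma\min\big\{\eps^\alpha s_1^q,\vartheta_\eps s_1^{p/d'}\big\}\dy+c\vartheta_\eps\int_{Q'}\gamma s_2^{p/d'}\dy .
\]
The first integrand tends to zero in measure, and it is equi-integrable because $\vartheta_\eps$ is bounded. The last term is at most $c\vartheta_\eps X_\eps^{1/d'}$ by H\"older's inequality. Thus
\[
X_\eps\le c(\data)\,\vartheta_\eps X_\eps^{1/d'}+o(1)\quad\mbox{as }\eps\to0 .
\]
Under \eqref{pq} we have $\vartheta_\eps\to0$. Under \eqref{pqe} we have $d'=1$ and $\vartheta_\eps\to\omega^\alpha$, and we decrease $\omega_0$ so that $c\,\omega_0^\alpha\le1/2$. In both cases $X_\eps\to0$. Hence $DU_\eps\to Du$ in measure in $Q_\rr$, and $u$ inherits \eqref{est} from the maps $U_\eps$.\qed

\subsection{Proof of the corollaries}
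\begin{proof}[Proof of Corollary \ref{c1}]
We use De Giorgi's iteration; compare \cite{ko2} for double phase equations. Let $p_*:=p(n+2)/n$. For $Y$ vanishing on the lateral boundary,
\begin{equation}\label{emb}
\int|Y|^{p_*}\dy\le c\int|DY|^p\dy\,\Big(\sup_t\int Y^2\dx\Big)^{p/n},
\end{equation}
see \cite[Chapter I]{db}. In particular $u\in L^{p_*}_{\rm loc}$.

Let $\zeta$ be a cut-off function in a cylinder $Q\Subset\Omega_T$. Let $P(\xi):=\chi(|\xi|)\xi/|\xi|$, where $\chi\in C^1$ is bounded, vanishes near zero, and $0\le\chi'\le1$. We multiply $\partial_t[u]_\eps=\diver[a(Du)]_\eps$ by $\zeta^qP([u]_\eps)$. The gradient of $[\zeta^qP([u]_\eps)]_\eps$ converges in measure to $D(\zeta^qP(u))$. It is bounded both by $C/\eps$ and by $C+|Du|*\phi_\eps*\phi_\eps$. So Lemma \ref{jen} allows us to let $\eps\to0$. Note that
\[
a(Du)\cdot DP(u)\ge\min\{\chi'(|u|),\chi(|u|)/|u|\}\,g(|Du|)|Du|.
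\]
For $k\ge1$ we let $\chi'\uparrow\mathbf 1_{(k,\infty)}$. Using $s^p+g(s)^{q'}\lesssim1+g(s)s$, Young's inequality and $\max\{q,2\}\le p_*$, we obtain
\[
\sup_t\int\zeta^q(|u|-k)_+^2\dx+\int_Q\zeta^q\Big(1-\frac k{|u|}\Big)_+|Du|^p\dy\le c\int_{Q\cap\{|u|>k\}}(1+|D\zeta|^q+|\partial_t\zeta|)|u|^{p_*}\dy .
\]
Given $Q_{2r}\Subset\Omega_T$, let $k_i:=(2-2^{-i})k$ and $Y_i:=\int_{Q_{(1+2^{-i})r}}(|u|-k_i)_+^{p_*}\dy$. We use the last inequality at the level $\tilde k_i:=(k_i+k_{i+1})/2$. Where $|u|>\tilde k_i$ we have $|u|\le c2^i(|u|-k_i)$, and where $|u|>k_{i+1}$ we have $1-\tilde k_i/|u|\ge2^{-i}/c$. So \eqref{emb} gives $Y_{i+1}\le C^{i+1}Y_i^{1+p/n}$, with $C$ independent of $k$. Since $Y_0\to0$ as $k\to\infty$, for large $k$ we get $Y_i\to0$. Hence $|u|\le2k$ in $Q_r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
On any ball in $\Omega$, Morrey's inequality gives $\eqref{ref}_2$ with $\alpha=1-n/d$ and $\gamma(t)=c\|\tilde\gamma(\cdot,t)\|_{L^d(\Omega)}$. Then \eqref{gamma} means $d>n+2$, and \eqref{pq} becomes \eqref{pqs}.
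\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
Since $q-1<p$, the function $g(|Du|+C)$ is locally integrable for every $C$, so the Euler--Lagrange system holds. Let $\zeta\in C_c^\infty(\Omega,[0,1])$ and $u_\tau:=(1-\tau\zeta^q)u$ for $\tau\in(0,1]$. By convexity,
\[
G(|Du_1|)\le G(|Du|)+\zeta^qG(q|u||D\zeta|/\zeta)\in L^1_{\rm loc}.
\]
The quotients $(G(|Du_\tau|)-G(|Du|))/\tau$ have nonnegative integrals by minimality. As $\tau\downarrow0$ they decrease to $-a(Du)\cdot D(\zeta^qu)$. Monotone convergence gives $\int\zeta^qg(|Du|)|Du|\dx\le\int g(|Du|)|u||D\zeta^q|\dx<\infty$. Thus $u$ is locally a stationary weak solution, and Theorem \ref{t1} applies with $d=\infty$.
\end{proof}

\section{Sharpness of the threshold}\label{sharp}
To prove Theorem \ref{t3} we construct a self-similar scalar solution depending on one space variable $x\in(-1,1)$. Dummy variables and null components can be added afterwards. Since $q>p+\alpha-p/d$, we can fix $\kappa\in(0,1)$ so close to one that
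\begin{equation}\label{kap}
\alpha-\sigma<\frac md,\qquad\mbox{where}\quad\sigma:=\kappa(q-p),\quad m:=2+\kappa(p-2)>1 .
\end{equation}

\subsubsection*{Step 1: The profile}
Let $Z_1,Z_2$ be smooth nondecreasing functions on $(0,\infty)$ with
\[
Z_1(s)=s^\kappa\ \mbox{ for }s\le\tfrac12,\quad Z_1(s)=1\ \mbox{ for }s\ge1,\qquad Z_2(s)=0\ \mbox{ for }s\le1,\quad Z_2(s)=1-s^{-m}\ \mbox{ for }s\ge2 .
\]
For $\eps\in(0,1)$, $R\ge1$ and $s>0$, set
\[
Z(s):=Z_1(s)-\eps Z_2(s/R),\qquad U(s):=s^{1-\kappa}Z(s),\qquad\mathcal F(s):=-\int_s^\infty\tau^{2-\kappa}Z'(\tau)\dd\tau .
\]
The integral converges because $1-\kappa-m=-1-\kappa(p-1)$. Near zero, $U(s)=s$ and $\mathcal F'(s)=\kappa s$. So $U$ and $\mathcal F$ extend smoothly to $\R$, as an odd and an even function respectively.

We have $U'=s^{-\kappa}((1-\kappa)Z+sZ')$. This is positive for $s\le R$. It is also positive for $s\ge R$ if $\eps$ is small, independently of $R$. The contribution of $Z_1$ to $\mathcal F$ lies in $[-1,0]$ and vanishes for $s\ge1$. The contribution of $Z_2$ is positive, and equals a fixed multiple of $\eps R^{2-\kappa}$ for $s\le1$. Hence $\mathcal F>0$ if $R$ is large. For $s\ge2R$,
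\[
U'(s)=s^{-\kappa}(c_1+c_2s^{-m}),\qquad\mathcal F(s)=c_3s^{-\kappa(p-1)},\qquad c_1,c_3>0 .
\]
Therefore $\mathcal F\ge\nu(U')^{p-1}$ on $\R$ for some $\nu>0$, and
\begin{equation}\label{sym}
\mathcal B:=\frac{\mathcal F-\nu(U')^{p-1}}{(U')^{q-1}}\quad\mbox{satisfies}\quad0\le\mathcal B(s)\le C(1+|s|)^\sigma,\quad|\mathcal B'(s)|\le C(1+|s|)^{\sigma-1}.
\end{equation}

\subsubsection*{Step 2: The solution}
For $t\in(-1,0)$ let $\rho(t):=(m|t|)^{1/m}$, so that $\rho'=-\rho^{1-m}$, and define
\[
u(x,t):=\rho^{1-\kappa}U(x/\rho),\qquad b(x,t):=\rho^\sigma\mathcal B(x/\rho).
\]
For $x>0$ we have $u=x^{1-\kappa}Z(x/\rho)$. Using symmetry, we find
\[
\partial_tu=\rho^{-1-\kappa(p-1)}\mathcal F'(x/\rho),\qquad\nu u_x^{p-1}+b\,u_x^{q-1}=\rho^{-\kappa(p-1)}\mathcal F(x/\rho).
\]
Thus $\partial_tu=(\nu u_x^{p-1}+b\,u_x^{q-1})_x$ with $u_x>0$. We have $|u|\le|x|^{1-\kappa}$, and $u$ is continuous up to $t=0$. The energy density is at most $C(\rho+|x|)^{-\kappa p}\le C|x|^{-\kappa}\rho^{-\kappa(p-1)}$, which is integrable since $\kappa<1$ and $\kappa(p-1)<m$. However,
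\[
u_x(0,t)=\rho(t)^{-\kappa}\to\infty\quad\mbox{as }t\uparrow0 .
\]

By \eqref{sym}, $b$ is nonnegative and bounded, and
\[
|b_x|\le C(\rho+|x|)^{\sigma-1}\le C(1+\rho^{\sigma-\alpha})|x|^{\alpha-1}.
\]
Hence $[b(\cdot,t)]_{C^{0,\alpha}}\le C(1+|t|^{(\sigma-\alpha)/m})$, which belongs to $L^d(-1,0)$ by \eqref{kap}.

Finally, for $t\in(0,1)$ we set $b=0$. We continue $u$ as the solution of $\partial_tu=\nu(|u_x|^{p-2}u_x)_x$ with homogeneous Neumann conditions and initial datum $u(\cdot,0)$, which is bounded and has finite energy. The singular point $(0,0)$ is now interior. An affine change of time, with $b$ replaced by $b/\nu$, puts the equation in the form \eqref{dp}. This proves Theorem \ref{t3}.\qed

\end{document}
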